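# The Fargues–Scholze parameters of epipelagic and inertially discrete supercuspidal representations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Kaletha's explicit local Langlands correspondence, with its rectifying characters, agrees with the Fargues–Scholze correspondence on the whole Weil group for supercuspidal representations attached to totally ramified tori. This covers all of Kaletha's epipelagic packets, for every tamely ramified group. When $p$ does not divide the order of the Weyl group, it covers all inertially discrete parameters. We deduce the Kottwitz conjecture for these packets, for all cocharacters, including the Weil action and the concentration in middle degree.

## 1. Introduction

Let $p$ be odd and $F/\mathbb Q_p$ finite, with uniformizer $\varpi$, residue field $k=\mathbb F_q$, and Galois, Weil, inertia and wild inertia groups $\Gamma\supset W_F\supset I\supset P_F$. Coefficients lie in $\Lambda=\overline{\mathbb Q}_\ell$, $\ell\ne p$, with $\sqrt q$ fixed. Let $G/F$ be connected reductive.

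Kaletha [K1] constructed the epipelagic $L$-packets of tamely ramified groups, and in [K2] he extended the recipe to regular supercuspidal representations. It matches a representation induced from a character $\theta$ of an elliptic torus $T$ with a parameter ${}^Lj\circ\varphi_\theta$. When $T$ is ramified, the embedding ${}^Lj$ involves Gauss sums and $\theta$ must be twisted by a sign character. Fargues and Scholze [FS] have since attached a canonical semisimple parameter $\varphi_\pi$ to every irreducible $\pi$, so one can ask whether the recipe is correct.

### Previous results

- For inner forms of $\mathrm{GL}_n$ the answer is yes, by [FS], [HKW], Oi–Tokimoto [OT] and Tokimoto [To]. For classical groups there are comparisons with the endoscopic classification, by Oi [Oi] for toral packets and by Daniels–van Hoften–Kim–Zhang [DHKZ] for $\varphi_\pi$.
- For general groups the best result is due to Cotner and Feng [CF, II, Thms. 1.1.1, 1.2.1], building on [Co]. If $p$ does not divide the order of the Weyl group, the two parameters agree on inertia, and on the Weil group of an explicit unramified extension. They agree fully if $T$ is maximally unramified or $G_{F^{\rm ur}}\cong \mathrm{SL}_n$.
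- Hansen–Kaletha–Weinstein [HKW] treat the Kottwitz conjecture in a Grothendieck group, without the Weil action. Takaya [Ta] finds middle-degree contributions near unramified CM points.

For ramified tori this leaves the image of Frobenius open, and that is what the rectifying characters govern. For example, let $G=E_8$ and let $\Gamma$ act on $X_*(T)$ by $\pm1$ through a ramified quadratic extension. Then 256 different epipelagic parameters have the same restriction to the Weil group of the unramified quadratic extension.

### New results

Let $T\subset G$ be a maximal torus split by a tame Galois extension $E/F$, with roots $\Phi$ and Weyl group $\Omega$. Let $\theta$ be a character of $T(F)$ and $\theta_E=\theta\circ N_{E/F}$. Consider the following conditions.

- **(a)** $X_*(T_{\rm ad})^I=0$.
- **(b)** The stabilizer of $\theta_E|_{T(E)_{0+}}$ in $\Omega$ is trivial.
- **(c)** For each $r$, the roots $\alpha$ for which $\theta_E\circ\alpha^\vee$ has depth at most $r$ form a Levi subsystem.

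They hold in two settings:

1. the epipelagic pairs of [K1], of depth $1/m$ with $p\nmid 2m$;
2. for $p\nmid|\Omega|$, all regular pairs of [K2] satisfying (a), of any depth and with Howe factorization of any length.

In both, Kaletha's representation is compactly induced from a type $\kappa_\theta$, recalled in §2 together with ${}^Lj$.

**Theorem A.** *Assume (a), (b), (c). If an irreducible supercuspidal representation $\pi$ of $G(F)$ contains $\kappa_\theta$, then $\varphi_\pi$ is $\widehat G$-conjugate to ${}^Lj\circ\varphi_\theta$.*

Call $\varphi$ *inertially discrete* if the connected centralizer of $\varphi(I)$ in $\widehat G$ is central.

**Corollary B.** *Let $G$ be tamely ramified and $p\nmid|\Omega|$. The fibre of $\pi\mapsto\varphi_\pi$ over an inertially discrete parameter is exactly Kaletha's $L$-packet. In particular it is nonempty.*

Each $\lambda\in X_*(T)_\Gamma$ defines a basic $G$-bundle $\mathcal E_\lambda$ on the Fargues–Fontaine curve, and an inner form $G_\lambda\supset T$. Let $\pi_\lambda$ be Kaletha's representation of $G_\lambda(F)$ attached to $(T,\theta)$. The centralizer of $\varphi={}^Lj\circ\varphi_\theta$ is $S_\varphi=\widehat T^\Gamma$, with character group $X_*(T)_\Gamma$. Write $\mathbb T_V$ for the Hecke operators, normalized as in §5.

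**Corollary C (Kottwitz conjecture).** *In settings 1 and 2, let $V$ be an algebraic representation of $\widehat G\rtimes W_{F_1}$, with $F_1/F$ finite, and let $b\in B(G)$. Then $i_b^*\mathbb T_V\,i_{1!}\pi_0$ is concentrated in degree $0$. As a representation of $G_b(F)\times W_{F_1}$ it is*
$$\bigoplus_{\lambda:\ \mathcal E_\lambda\cong\mathcal E_b}\pi_\lambda\boxtimes V[-\lambda],$$
*where $V[-\lambda]$ is the $(-\lambda)$-eigenspace of $S_\varphi$, with $W_{F_1}$ acting through $\varphi$.*

We do not treat tori that are neither maximally unramified nor totally ramified. For those, [CF, II, Thm. 1.3.2] descends to the totally ramified case, but it gives the descent of $\varphi_\pi$ only on inertia. We use [CF] only in Corollary B.

### Method

We construct neighbourhoods of CM points in the spaces of local shtukas, for all cocharacters at once. Their reductions depend only on a Heisenberg group. This group is the same for $G$ as for a product $G^\natural$ of a torus and groups of rank one, for which the theorem is known. We show that the cohomology of the reductions maps onto the extremal weight lines, compatibly with tensor products. Comparing $G$ with $G^\natural$ then determines $\varphi_\pi$, and no Gauss sum has to be evaluated.

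Affinoids around CM points go back to Yoshida, Boyarchenko–Weinstein [BW] and Imai–Tsushima [IT], and their use to compute parameters to Mieda [Mi]. We also borrow from Gleason's specialization maps [Gl], the canonical intertwiners of Gurevich–Hadani [GH], Kiers's orbits in convolution fibres [Ki], and Drinfeld's use of the regular representation [LZ].

### Results used

From [FS] we use the following:

- geometric Satake (Ch. VI);
- preservation of compactness and admissibility by Hecke operators (§IX.2);
- the spectral action (Ch. X);
- compatibility of $\varphi_\pi$ with tori, twists, products, Weil restriction, maps that are isomorphisms on adjoint groups, and parabolic induction (Thm. I.9.6).

We also use two further statements.

- **(GL2)** For inner forms of $\mathrm{GL}_2$ and odd $p$, the parameter that [K2] attaches to a regular supercuspidal $\pi$ is $\varphi_\pi$. This combines [FS, I.9.6], [HKW, Thm. 1.0.3], [OT, Thm. 1.1] and [To, Thm. 0.1].
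- **(PRV)** If $v_i$ are nonzero extremal weight vectors in irreducible $\widehat G$-modules $V_i$, with weights summing to zero, then $v_1\otimes v_2\otimes v_3$ has nonzero image in the coinvariants. This follows from Kumar's theorem [Ku] that the submodule generated by $v_1\otimes v_2$ contains $V_3^*$.

## 2. Types and a Heisenberg group

We need some non-elliptic tori as well. A *datum* $(G,T,x,\theta)$ consists of a pair satisfying (b) and (c), and a $\Gamma$-fixed point $x$ of the reduced apartment of $T$ that becomes hyperspecial over a tame extension. Under (a) there is exactly one such $x$, the barycentre of the inertial orbit of a special vertex.

Normalize $v(\varpi)=1$. By (b), the character $\theta_\alpha=\theta_E\circ\alpha^\vee|_{1+\mathfrak p_E}$ is nontrivial. Let $r_\alpha>0$ be its depth. Fix a character $\psi_F$ of $F$ inducing a nontrivial character $\psi$ of $k$. Define the leading term $a_\alpha$ by
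$$\theta_\alpha(1+z)=\psi_F(\operatorname{tr}_{E/F}a_\alpha z)\qquad (v(z)\ge r_\alpha).$$
Enlarge $E$ so that $E=F'(\varpi^{1/e})$ with $F'/F$ unramified, $x$ is hyperspecial over $E$, and all $r_\alpha/2$ lie in $\frac1e\mathbb Z$. Choose a Chevalley system $u_\alpha$ at $x$, and a base $\Delta$ for which the subsystems in (c) are standard.

For a $\varpi$-adically complete torsion-free $O_E$-algebra $A$, let $\mathcal J(A)\subset G_{\rm sc}(A)$ be the closed subgroup generated by
$$u_\alpha(\varpi^{r_\alpha/2}A)\quad(\alpha\in\Phi),\qquad \alpha^\vee(1+\varpi^{r_\alpha}A)\quad(\alpha\in\Delta).\tag{1}$$
By (c) it contains $\alpha^\vee(1+\varpi^{r_\alpha}A)$ for every root, so $\mathcal J$ is Galois stable. Also
$$r_{i\alpha+j\beta}\le\max(r_\alpha,r_\beta)<r_\alpha+r_\beta.\tag{2}$$
Hence, by the Chevalley relations (compare [BT, §6.4]), each element is uniquely a product of factors (1), taken in any fixed order.

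Let $\mathsf U^\alpha$ be the $\bar k$-line obtained by reducing the lattice $\mathfrak g_{\alpha,x,r_\alpha/2}$. Make $\mathsf U=\bigoplus\mathsf U^\alpha$ symplectic by pairing $\mathsf U^\alpha$ with $\mathsf U^{-\alpha}$ through $\langle X,Y\rangle=a_\alpha[X,Y]/d\alpha^\vee(1)$. Let $\mathsf H=\mathsf U\times\mathbb G_a$, with product
$$(y,z)(y',z')=(y+y',\,z+z'+\tfrac12\langle y,y'\rangle).$$
There is a Galois-equivariant reduction homomorphism from $\mathcal J$ to $\mathsf H$. It sends root groups to the lines $\mathsf U^\alpha$ and $\alpha^\vee(1+z)$ to $(0,\overline{a_\alpha z})$. Indeed, by (2) the only commutators that survive are those of opposite roots, and these are computed in $\mathrm{SL}_2$.

By tameness, $J=\mathcal J(O_E)^\Gamma$ surjects onto $\mathsf J=\mathsf H(\bar k)^\Gamma$, a finite Heisenberg group with centre $k$. Let $\rho_\psi$ be the Heisenberg–Weil representation of $T(F)_x\ltimes\mathsf J$ with central character $\psi$ [Ge].

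Let $F_\alpha$ and $F_{\pm\alpha}$ be the fields of definition of $\alpha$ and $\{\pm\alpha\}$, and $k_\alpha$ the residue field of $F_\alpha$. Call $\alpha$ a *jump* if $r_\alpha/2$ is a jump of the filtration of $\mathfrak g_\alpha(F_\alpha)$ at $x$. Kaletha's corrections [K1], [K2, §§4.7, 5.3] are as follows.

- If $F_\alpha=F_{\pm\alpha}$, then $\chi_\alpha=1$. The character $\epsilon_\alpha$ of $k_\alpha^\times$ is quadratic for a jump and trivial otherwise.
- If $F_\alpha/F_{\pm\alpha}$ is unramified quadratic, then $\chi_\alpha$ is the unramified quadratic character of $F_\alpha^\times$. The character $\epsilon_\alpha$ of the norm-one subgroup of $k_\alpha^\times$ is quadratic for a jump and trivial otherwise.
- If $F_\alpha/F_{\pm\alpha}$ is ramified, then $\chi_\alpha$ is the tame extension of the norm residue character for which $\chi_\alpha(2a_\alpha)$ is the Langlands constant $\lambda_{F_\alpha/F_{\pm\alpha}}(\psi_F\circ\operatorname{tr}_{F_{\pm\alpha}/F})$. The character $\epsilon_\alpha$ of $\{\pm1\}$ sends $-1$ to the toral invariant of $\alpha$.

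Put $\epsilon(t)=\prod_{\alpha\in\Phi/\pm\Gamma}\epsilon_\alpha(\overline{\alpha(t)})$ and $\kappa_\theta=\theta\epsilon\otimes\rho_\psi$, a representation of $T(F)_x\ltimes J$. Let ${}^Lj$ be the Langlands–Shelstad embedding [LS, §2.6] for the data $\chi_\alpha$. It is trivial on $P_F$.

In setting 2, the image of $T(F)\ltimes J$ in $G(F)$ is Yu's inducing subgroup [Yu]. His representation pulls back to $\theta\otimes\rho_\psi$, because his symplectic spaces are the parts of $\mathsf U^\Gamma$ with fixed $r_\alpha$ and his characters multiply to $\theta$. So Kaletha's representation is induced from $\kappa_\theta$. In setting 1 there are no jumps, and $\kappa_\theta$ is the inducing character of [K1].

## 3. Neighbourhoods of CM points

Fix a datum. Let $S\subset T$ be the largest subtorus whose image in $T_{\rm ad}$ is anisotropic over $F^{\rm ur}$, and let $X=X_*(S)$. Under (a), $S=T$. From now on $\lambda,\mu,\nu\in X$.

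### Period rings

Let $C=\widehat{\overline F}$. A *test object* is a strictly totally disconnected $\operatorname{Spa}(R,R^+)$ over $C^\flat$. These form a basis of the v-topology [Sc]. Write $\bar R=R^+/R^{\circ\circ}$, write $W$ for ramified Witt vectors, and write $\sigma$ for their Frobenius.

Put $t=\varpi^\flat$, $u=\varpi/[t]$ and $\xi=u-1$, and define
$$B^\circ=W(R^+)[u^{\pm1}]^\wedge_\varpi,\qquad A^+=(B^\circ)^\wedge_\xi,\qquad A=A^+[1/\xi]^\wedge_\varpi .$$
The ring $B=B^\circ[1/\varpi]$ consists of the functions on the circle $|u|=1$ in the covering $\mathcal Y_R$ of the Fargues–Fontaine curve. The untilt $\infty$ is $\xi=0$. We have $A^+/\xi=R^{\sharp+}$, $A^+\subset B^+_{\rm dR}$ and $A/\varpi=(R^+/t)((\xi))$. So there is a reduction map $A\to\bar R((\xi))$, which does not depend on the choice of $t$.

The ring $A^+$ contains $O_E$, with $\varpi^{1/e}=[t^{1/e}](1+\xi)^{1/e}$. Let $B_e\subset B[1/\xi]$ be the ring of functions on the curve with poles only at $\infty$. For $c\in\frac1e\mathbb Z$ put $B_e^c=B_e\cap\varpi^cA$.

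**Lemma 1.**

(i) *The map $B_e^c\oplus\varpi^cA^+\to\varpi^cA^+[1/\xi]$ is onto. Its kernel is the group of continuous $F$-valued functions of valuation at least $c$.*

(ii) *For $s\in B_e^c$, the reduction of $\varpi^{-c}s$ lies in $u^{-c}\bar R[u^{\pm1},\xi^{-1}]$ and has no pole at $u=0,\infty$. Its value at $0$ is the $q$-th power of its value at $\infty$.*

*Proof.* The kernel is as stated because $B_e\cap B_{\rm dR}^+=\underline F$. Assume $-1<c\le0$. It suffices to find, for each principal part $h=[t^c]a\xi^{-n}$ with $a\in W(R^+)$ and $n\geq1$, one $s\in B_e^c$ with that principal part which satisfies (ii).

Expand $h$ in powers of $u$, as an element of $W(R)$. Since étale covers of $R$ split, there is $y\in W(R)$ with $\sigma y-y=h$. Then $y=\sigma^{-1}h+\dots+\sigma^{-j}h+\sigma^{-j}y$ for every $j$. The module
$$[t^{c/q}]\,W(R^+)[[\sigma^{-1}u]]=\Big\{\sum[b_i]\varpi^i: b_i\in t^{(c-i)/q}R^+\Big\}$$
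contains $\sigma^{-i}h$ for $i\geq 1$. Modulo any given power of $\varpi$ it contains $\sigma^{-j}y$ for large $j$. (If $c=0$, use that the constant term $y_0$ is integral over $R^+$.) So it contains $y$, and $y$ converges where $|\sigma^{-1}u|<1$. This region includes the circle $|u|=1$.

The meromorphic function $s=y+\sum_{j\ge0}\sigma^jh$ is $\sigma$-invariant, so it defines an element of $B_e$ with principal part $h$. For $j\ge1$ we have $\sigma^jh\in[t^{c+(c+n)(q^j-1)}]B^\circ$. Hence $s\in B_e^c$, and these terms disappear on reduction.

If $c<0$, the reduction of $\varpi^{-c}s$ is $\bar a u^{-c}\xi^{-n}$, which vanishes at $0$ and $\infty$. If $c=0$, it is $\bar a\xi^{-n}+\bar y_0$, and $\bar y_0^q-\bar y_0=(-1)^n\bar a$. ∎

Let $\widehat B_e$ and $\widehat B_e^c$ denote closures in $A[1/\varpi]$. Completing the exact sequence in (i) gives
$$\varpi^cA=\widehat B_e^c+\varpi^cA^+,\qquad \widehat B_e\cap A^+[1/\varpi\xi]=B_e.\tag{3}$$
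Let $A^-=\bigoplus_{0\le i<e}\widehat B_e^{-i/e}\otimes\varpi^{i/e}O_{F'}$. This is the subring of $\widehat B_e\otimes_FE$ of elements all of whose Galois conjugates map into $A$. Thus $\mathcal J(A)\cap G_{\rm sc}(\widehat B_e)=\mathcal J(A^-)^\Gamma$.

Write $\xi^\mu=\mu(\xi)$. The next lemma is where total ramification enters.

**Lemma 2.** *Let $R=C^\flat$ and $f\in S(B[1/\xi])\cap\xi^\mu S(B_{\rm dR}^+)$. Then $\alpha(f)\in\xi^{\langle\alpha,\mu\rangle}(A^+)^\times$ for every root $\alpha$.*

*Proof.* The element $\alpha(f)$ is a unit of $B[u^{1/e},1/\xi]$. The Gauss valuation on this ring is inertia invariant. It is multiplicative, since $\bar k[u^{\pm1/e}]$ is a domain. The product of the inertial conjugates of $\alpha$ is trivial on $S$, so $\alpha(f)$ has valuation zero.

Divide $\alpha(f)$ by suitable powers of the $u^{1/e}-\zeta$, $\zeta^e=1$. The result is a unit of $B[u^{1/e}]$ of valuation zero, hence a unit of $B^\circ[u^{1/e}]$. In $A^+$, the factor with $\zeta=1$ is $\xi$ times a unit, and the other factors are units. ∎

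### Factorization

Let $\mathcal P_\mu$ be the $S$-bundle obtained by Beauville–Laszlo gluing along $\xi^\mu$. Let $\mathcal E_\mu$ be the induced basic $G$-bundle, with automorphism group $G_\mu(F)$. Put
$$\mathcal J_\mu=\xi^\mu\mathcal J(A^+)\xi^{-\mu},\qquad \mathcal J^-=\mathcal J(A)\cap G_{\rm sc}(B_e),\qquad J_\mu=\mathcal J^-\cap\mathcal J_\mu .$$
Inside $\mathcal J^{\rm mer}=\mathcal J(A)\cap G_{\rm sc}(A^+[1/\xi])$, the group $\mathcal J_\mu$ is the stabilizer of the point $\xi^\mu$ of the $B_{\rm dR}^+$-Grassmannian $\mathrm{Gr}$.

**Proposition 3.** *We have $\mathcal J^{\rm mer}=\mathcal J^-\mathcal J_\mu$. The group $J_\mu$ is the profinite group $J$ of the datum $(G_\mu,T,x,\theta)$.*

*Proof.* First let $\mu=0$. Filter $\mathcal J$ by raising the exponents in (1) by $1/e$, alternately for the roots and for the torus. Each graded piece is the reduction of a Galois-stable lattice. By tameness, such a lattice has the form $\bigoplus\varpi^{c_i}O_Ee_i$ with $F$-rational $e_i$, and taking Galois invariants is exact.

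By (3), the multiplication map $\mathcal J(A^-)^\Gamma\times\mathcal J(A^+)\to\mathcal J(A)$ is onto on graded pieces. By completeness it is onto. If the product lies in $\mathcal J^{\rm mer}$, the first factor lies in $G_{\rm sc}(B_e)$, again by (3). The assertion about $J_0$ follows from Lemma 1(i).

In general, $\mathcal P_\mu$ is isomorphic to the bundle of some $b\in S(\breve F)$. An isomorphism is given by a meromorphic $S$-valued function $f$ on $\mathcal Y_{C^\flat}$, as in Lemma 2, and $G(B_e)=fG_b(B_e)f^{-1}$. The $\alpha(b)$ are units, so $(G_b,T,x,\theta)$ is a datum with the same group $\mathcal J(A)$. By Lemma 2, conjugation by $f$ preserves $\mathcal J^{\rm mer}$ and carries $\mathcal J_0$ to $\mathcal J_\mu$. Apply the first case to $G_b$. ∎

Define
$$M_{\lambda\mu}=\mathcal J^-\cap\mathcal J_\lambda\mathcal J_\mu,\qquad D_{\lambda\mu}=\mathcal J_\lambda/(\mathcal J_\lambda\cap\mathcal J_\mu),\qquad D_{\lambda\mu\nu}=\mathcal J_\lambda/(\mathcal J_\lambda\cap\mathcal J_\mu\cap\mathcal J_\nu).$$
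By Proposition 3, $M_{\lambda\mu}\to D_{\lambda\mu}$ is a $J_\mu$-torsor. The points of $M_{\lambda\mu}$ give modifications between $\mathcal E_\mu$ and $\mathcal E_\lambda$ close to the CM point $1$.

Let $Z_{\lambda\mu}$ and $Z_{\lambda\mu\nu}$ be the orbits of $\xi^\mu$ and $(\xi^\mu,\xi^\nu)$ under $\xi^\lambda G(B^+_{\rm dR})\xi^{-\lambda}$. The first is a Schubert cell. Counting roots gives their dimensions:
$$d_{\lambda\mu}=\sum_{\alpha>0}|\langle\alpha,\mu-\lambda\rangle|,\qquad \tfrac12(d_{\lambda\mu}+d_{\mu\nu}+d_{\nu\lambda}).$$
Filtering by powers of $\xi$ exhibits each $Z$ as an iterated affine space bundle over a smooth connected variety. By (1) and $A^+/\xi=R^{\sharp+}$, it exhibits $D$ as a quasicompact open subspace of $Z$, an iterated bundle of closed polydiscs.

Call $(\lambda,\mu,\nu)$ *aligned* if $\mu-\lambda$ and $\nu-\mu$ lie in a common closed Weyl chamber.

**Lemma 4.**

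(i) *For an aligned triple, multiplication $M_{\lambda\mu}\times^{J_\mu}M_{\mu\nu}\to M_{\lambda\nu}$ is an isomorphism.*

(ii) *In $\widetilde M=M_{\lambda\mu}\times^{J_\mu}M_{\mu\nu}\times^{J_\nu}M_{\nu\lambda}$, the locus where $g_1g_2g_3\in\mathcal J_\lambda$ is identified with $D_{\lambda\mu\nu}\times J_\lambda$ by $(g_1\mathcal J_\mu,\ g_1g_2\mathcal J_\nu,\ g_1g_2g_3)$.*

*Proof.* Intersections of the groups $\mathcal J_\lambda$ are computed factor by factor in (1). For an aligned triple this gives $\mathcal J_\lambda\cap\mathcal J_\nu\subset\mathcal J_\mu=(\mathcal J_\lambda\cap\mathcal J_\mu)(\mathcal J_\mu\cap\mathcal J_\nu)$, which proves (i).

For (ii), order the factors so that the roots with $\langle\alpha,\nu\rangle<\langle\alpha,\mu\rangle$ come first. Then $\mathcal J_\nu\mathcal J_\mu$ is also described factor by factor, and therefore
$$\mathcal J_\lambda\mathcal J_\mu\cap\mathcal J_\nu\mathcal J_\mu=(\mathcal J_\lambda\cap\mathcal J_\nu)\mathcal J_\mu.$$
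On the locus, $g_1g_2\in\mathcal J_\lambda\mathcal J_\nu$. Translate by $\mathcal J_\lambda$ so that the second coset is trivial. The displayed identity then lets us make the first coset trivial too. So the possible pairs of cosets form a single $\mathcal J_\lambda$-orbit, and Proposition 3 finishes the proof. ∎

## 4. The model over the residue field

Work with functors on $\bar k$-algebras. Put $\mathsf U_\lambda=\xi^\lambda\mathsf U[[\xi]]$ and $\mathsf H_\lambda=\mathsf U_\lambda\times\mathbb G_a[[\xi]]$.

Let $I$ act on $u^{1/e}$ as it does on $\varpi^{1/e}$. Let $\mathsf H^{\rm gl}$ be the group of $I$-invariant $\mathsf H$-valued rational functions of $u^{1/e}$ with poles only above $u=1$. Expansion at $u^{1/e}=1$ embeds it in $\mathsf H((\xi))$. The group $\mathsf H^I$ is defined over $k$, and we set
$$\mathsf H^-=\{g\in\mathsf H^{\rm gl}: g(0)=\operatorname{Fr}g(\infty)\},\qquad \mathsf J_\mu=\mathsf H^-\cap\mathsf H_\mu .$$

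By partial fractions, $\mathsf H^{\rm gl}\to\mathsf H((\xi))/\mathsf H_0$ is a trivial $\mathsf H^I$-torsor. The same holds with $\mathsf H_\mu$ in place of $\mathsf H_0$. To see this, conjugate by $\prod_\tau(\tau\mu)(\tau u^{1/e}-1)$, where $\tau$ runs over $\operatorname{Gal}(E/F')$. This function is regular at $0$ and $\infty$ in $T_{\rm ad}$, because $\mu\in X$.

The condition defining $\mathsf H^-$ is then a Lang equation. So $\mathsf H^-\to\mathsf H((\xi))/\mathsf H_\mu$ is a finite étale $\mathsf J_\mu$-torsor, and $\mathsf J_\mu$ is the group of rational points of a $k$-form of $\mathsf H^I$. It is a Heisenberg group with centre $k$.

By Lemma 1(ii), reduction maps $\mathcal J(A^-)^\Gamma$ into $\mathsf H^-$. It maps $J_\mu$ onto $\mathsf J_\mu$, since by §2 and Proposition 3 the image has order $q^{\dim\mathsf H^I}$.

Define schemes $\mathsf M_{\lambda\mu}$, $\mathsf D_{\lambda\mu}$, $\mathsf D_{\lambda\mu\nu}$, $\widetilde{\mathsf M}$ as in §3, with $\mathsf H$ in place of $\mathcal J$. Lemma 4 holds for them. Each $\mathsf D$ is an affine space of the same dimension as $D$. With $d=d_{\lambda\mu}$, let
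$$K_{\lambda\mu}=H^d_c(\mathsf M_{\lambda\mu},\Lambda)_\psi(d/2),$$
where the subscript means that $k$ acts by $\psi$. This is a $(\mathsf J_\lambda,\mathsf J_\mu)$-bimodule. The algebra $K_{\lambda\lambda}$ is the $\psi$-part of the group algebra of $\mathsf J_\lambda$, so it is a matrix algebra. Tensor products of such modules are taken over the intervening finite groups.

Restriction to $\mathsf D_{\lambda\mu\nu}\times\mathsf J_\lambda$, followed by integration over the first factor, defines
$$\operatorname{tr}:K_{\lambda\mu}\otimes K_{\mu\nu}\otimes K_{\nu\lambda}\to K_{\lambda\lambda}.$$

**Proposition 5.** *Each $K_{\lambda\mu}$ is an invertible bimodule, and $\operatorname{tr}$ is an isomorphism.*

*Proof.* A point of $\widetilde{\mathsf M}/k$ is a tuple $(y_0,\dots,y_3)\in\mathsf U_\lambda\times\mathsf U_\mu\times\mathsf U_\nu\times\mathsf U_\lambda$ whose sum $s$ lies in the image of $\mathsf H^-$. Tuples are taken modulo moving a common element of two adjacent lattices from one entry to the next. By the residue theorem, the cover $\widetilde{\mathsf M}$ is given by
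$$z^q-z=-Q(y),\qquad Q(y)=\tfrac12\operatorname{Res}_{u=1}\sum_{i<j}\langle y_i,y_j\rangle\frac{du}u .$$

The lattices have a common monomial basis. Checking one monomial at a time, each nonempty fibre of $y\mapsto s$ is a torsor under $\mathsf U_\lambda/(\mathsf U_\lambda\cap\mathsf U_\mu\cap\mathsf U_\nu)$, where $a$ acts by adding $(a,0,0,-a)$. This changes $Q$ by $\operatorname{Res}\langle a,s\rangle\,du/u$.

The lattice $\mathsf U_\lambda$ is its own orthogonal complement for the residue pairing. So if $s\notin\mathsf U_\lambda$, the function $Q$ is affine and nonconstant on the fibre, and the $\psi$-part of the compactly supported cohomology vanishes. The locus $s\in\mathsf U_\lambda$ is $\mathsf D_{\lambda\mu\nu}\times\mathsf J_\lambda$.

Thus $\operatorname{tr}$ is an isomorphism for the complexes $R\Gamma_c(\mathsf M_{\lambda\mu})_\psi[d](d/2)$. Taking $\nu=\lambda$ shows that these complexes are invertible, so those for $(\lambda,\mu)$ and $(\mu,\lambda)$ sit in single opposite degrees. Both degrees are nonnegative, since the $\mathsf M$ are smooth and affine. Hence both are zero. ∎

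Let $\mathcal W=S(B_e(C^\flat))\rtimes W_F$. It acts on $X$: an element $f\in\xi^\nu S(B^+_{\rm dR})$ translates by $\nu$, and $W_F$ acts through $\Gamma$. By Lemma 2, conjugation and the Galois action permute the spaces of §3 and their models, compatibly with reduction. The following is immediate from the definitions.

> **(Inv)** The models, the bimodules $K_{\lambda\mu}$, their products and the action of $\mathcal W$ depend only on the graded symplectic space $\mathsf U$ with its Galois action, and on the roots as characters of $S$.

## 5. From the model to Hecke operators

**Lemma 6.** *Let $Y$ be one of the spaces $D$, $M$, or a contracted product of them, and let $\mathsf Y$ be its model. There is a map $\operatorname{red}^*:H^*_c(\mathsf Y)\to H^*_c(Y)$, compatible with products, proper pullback and $\mathcal W$. For $Y=D$ it preserves the trace in top degree.*

*Proof.* Use coefficients $\mathbb Z/\ell^n$. For a test object, $\operatorname{Spa}(R,R^+)$ and $\operatorname{Spec}\bar R$ have the same underlying space and the same étale topos. The components of $\operatorname{Spec}\bar R$ are spectra of valuation rings.

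Choose a compactification $\mathsf Y^c$, and let $Y^c(R,R^+)=Y(R,R^\circ)$ be the canonical compactification [Sc, §18]. By the valuative criterion, reduction extends to $Y^c(R,R^+)\to\mathsf Y^c(\bar R)$. This gives a morphism of étale topoi.

The preimage of $\mathsf Y$ is $Y$. This is checked one polydisc at a time, since an element of $R^{\sharp\circ}$ lies in $R^{\sharp+}$ exactly when its residue lies in $\bar R$. Pulling back the extension by zero of the constant sheaf defines $\operatorname{red}^*$. Independence of $\mathsf Y^c$ and the compatibilities follow by passing to dominating compactifications.

Now let $Y=D$ have dimension $n$, and let $\mathbb B$ be the perfectoid unit disc. List the $n$ monomials $\xi^{i}\mathsf U^{\alpha}$ spanning $\mathsf D$ by increasing $i-\langle\alpha,\lambda\rangle$. Define a map $\mathbb B^n\to D$ by
$$(z_j)\mapsto\prod_j u_{\alpha_j}\big(\varpi^{r_{\alpha_j}/2}\xi^{i_j}[z_j]\big).$$
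Along the tower of polydiscs, it is a composite of base changes of the proper map $z\mapsto z^\sharp$ from $\mathbb B$ to the disc over $C$. Its composite with reduction is the usual reduction $\mathbb B^n\to\mathbb A^n$.

It therefore suffices to show that $\sharp$ and the usual reduction preserve traces in dimension one. In each case the fundamental class is the boundary of the Kummer class of the coordinate at infinity, and these Kummer classes correspond. ∎

### Satake sheaves

Choose positive roots, and identify $X_*(T)=X^*(\widehat T)$ with the weight lattice of the pinned dual group. Let $V_\mu$ be the irreducible representation with extremal weight $\mu$. It depends only on $\Omega\mu$. Let $L_\mu\subset V_\mu$ be the $\mu$-weight line.

The Satake sheaf of $V_\mu$ is $\Lambda[d](d/2)$ on the open cell. The fundamental class gives a highest weight vector, written $v_\mu$ for dominant $\mu$. Pinned automorphisms and $W_F$ permute these vectors. The embedding $V_{\mu+\nu}\to V_\mu\otimes V_\nu$ that is the identity on the open cell sends $v_{\mu+\nu}$ to $v_\mu\otimes v_\nu$. We suppress signs arising from the order of shifts. They depend only on the dimensions $d$, so they cancel in §7.

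For a sheaf $\mathcal F$ on $\mathrm{Bun}_G$, let $\mathcal F_\lambda$ be its stalk at $\mathcal E_\lambda$. By proper base change,
$$(\mathbb T_{V_{\mu-\lambda}}\mathcal F)_\lambda=R\Gamma(\mathrm{Gr},\ \mathrm{IC}_{Z_{\lambda\mu}}\otimes h^*\mathcal F),\tag{4}$$
where $h$ is the Beauville–Laszlo map. With the opposite convention for Hecke operators, replace $\xi^\lambda$ by $\xi^{-\lambda}$ throughout.

We only use sheaves $\mathbb T_Vi_{1!}\pi$ with $\pi$ admissible and integral. For integral models of these, the invariants of each stalk under an open pro-$p$ group form a perfect complex. So the maps below may be constructed modulo $\ell^n$, after which we pass to the limit and invert $\ell$.

### The action on stalks

The group $\mathcal W$ acts on $\bigoplus_\lambda\mathcal F_\lambda$, naturally in $\mathcal F$. An element $f$ acts as an isomorphism $\mathcal P_\lambda\cong\mathcal P_{\lambda+\nu}$, and $W_F$ acts by transport of structure. (The $\bar k$-linear action of $W_F$ on $\operatorname{Spd}C$ differs from the Galois action by absolute Frobenius, which acts trivially on cohomology.)

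Choose an isomorphism $\iota$ from the $S$-bundle of some $b\in S(\breve F)$ to $\mathcal P_\lambda$. The former bundle is defined over $\operatorname{Spd}\bar k$. Hence:

> **(Des)** An element $w\in W_F$ and the element $w(\iota)\iota^{-1}\in S(B_e)$ induce the same map $\mathcal F_\lambda\to\mathcal F_{w\lambda}$. This element depends neither on $\mathcal F$ nor on the group to which $S$ maps.

Let $N_\lambda(\mathcal F)\subset H^0(\mathcal F_\lambda)$ be the part on which $T(F)_{0+}$ acts by $\theta$, and $J_\lambda$ acts through $\mathsf J_\lambda$ with central character $\psi$.

For $w\in P_F$, the element $f$ in (Des) lies in $S(F)$. Formula (4) for the group $T$ gives $\theta'(f)=\lambda(\varphi_{\theta'}(w))$ for every character $\theta'$ of $T(F)$. So $f\in T(F)_{0+}$, and
$$w\in P_F\ \text{ acts on }N_\lambda(\mathcal F)\text{ by }\lambda(\varphi_\theta(w)).\tag{5}$$

### The maps $c_{\lambda\mu}$

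The sheaf $h^*\mathcal F$ becomes constant on $M_{\lambda\mu}$, with value $\mathcal F_\mu$. Apply $\operatorname{red}^*$, average over the pro-$p$ group $J_\mu$, and extend by zero from $D_{\lambda\mu}$ in (4). This gives natural $\mathcal W$-equivariant maps of $\mathsf J_\lambda$-modules
$$c_{\lambda\mu}:K_{\lambda\mu}\otimes N_\mu(\mathcal F)\to N_\lambda(\mathbb T_{V_{\mu-\lambda}}\mathcal F).$$
On the target, $W_F$ acts both by transport of structure and through the leg of the Hecke operator.

By base change, a composite of such maps is given by the same construction on the contracted product of the spaces $M$. The quotient of that product by the last group $J$ is open in the convolution Grassmannian.

Let $V_1,V_2,V_3$ correspond to $\mu-\lambda$, $\nu-\mu$, $\lambda-\nu$. By Lemma 4(ii), $D_{\lambda\mu\nu}$ is open in the fibre of the convolution map over $\xi^\lambda$. By homogeneity, so is $Z=Z_{\lambda\mu\nu}$. Its fundamental class defines an element of the degree zero stalk of the convolution product. Projecting to the skyscraper summand gives
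$$[Z]\in(V_1\otimes V_2\otimes V_3)_{\widehat G}.$$
This element depends only on the $\Omega$-orbit of the triple of differences, and is compatible with pinned automorphisms. If one difference is zero, then $[Z]\ne0$, because the duality pairing of Satake sheaves restricts to Poincaré duality on the open cell.

**Proposition 7.**

(i) *For an aligned triple, $K_{\lambda\mu}\otimes K_{\mu\nu}=K_{\lambda\nu}$, and $c_{\lambda\mu}c_{\mu\nu}$ is $c_{\lambda\nu}$ followed by the embedding $V_{\nu-\lambda}\to V_{\mu-\lambda}\otimes V_{\nu-\mu}$.*

(ii) *For any triple, $c_{\lambda\mu}c_{\mu\nu}c_{\nu\lambda}$ followed by the projection to coinvariants is*
$$k_1\otimes k_2\otimes k_3\otimes n\mapsto[Z]\otimes\operatorname{tr}(k_1\otimes k_2\otimes k_3)\,n.$$

*Proof.* Part (i) is Lemma 4(i). For (ii), a map to a skyscraper sheaf factors through restriction to the fibre over $\xi^\lambda$. By Lemma 4(ii), the composite therefore restricts a class on $\widetilde M$ to $D_{\lambda\mu\nu}\times J_\lambda$ and integrates it over $D_{\lambda\mu\nu}$. The resulting function on $J_\lambda$ acts on $n$, and the result is multiplied by $[Z]$. By Lemma 6, this function can be computed on the model. ∎

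## 6. The maps land in the extremal lines

Let $\pi$ be an integral irreducible representation containing $\kappa_\theta$, and let $\mathcal F=i_{1!}\pi$. Let $Z^1$ be the scheme of parameters. Let $\mathcal O$ be the coordinate ring of the fibre of $Z^1\to Z^1/\!/\widehat G$ at $\varphi_\pi$. Put
$$\mathcal N_\lambda=\bigoplus_{V\in\operatorname{Irr}\widehat G}V^*\otimes N_\lambda(\mathbb T_V\mathcal F).$$
On $Z^1/\widehat G$, the regular representation gives the direct image of the structure sheaf of $Z^1$. So the spectral action makes $\mathcal N_\lambda$ a $\widehat G$-equivariant $\mathcal O$-module. We obtain $\mathcal O$-linear, $\widehat G$-equivariant maps
$$c_{\lambda\mu}:K_{\lambda\mu}\otimes\mathcal N_\mu\to V_{\mu-\lambda}\otimes\mathcal N_\lambda .$$
They are $\mathcal W$-equivariant, with $W_F$ acting on the factors $V$ by the universal parameter. They are split injective, by Propositions 5 and 7(ii) for a degenerate triple. Wild inertia acts trivially on the model, so (5) gives:
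$$\varphi^{\rm univ}(w)=(\mu-\lambda)(\varphi_\theta(w))\ \text{ on the image of }c_{\lambda\mu},\quad w\in P_F.\tag{6}$$

We need the following condition, which is equivalent to (b) when $S=T$.

- **(d)** No root vanishes on $X$. For each $\omega\ne1$ in $\Omega$ there is $\mu\in X$ with $\theta_E\circ\omega\mu\ne\theta_E\circ\mu$ on $1+\mathfrak p_E$.

**Proposition 8.**

(i) *If $S=T$, then $\varphi_\pi|_{P_F}$ is conjugate to $\varphi_\theta|_{P_F}$.*

(ii) *Assume (d), and suppose that $\varphi=\varphi_\pi$ equals $\varphi_\theta$ on $P_F$. Let $N_\lambda$ be the fibre of $\mathcal N_\lambda$ at $\varphi$. Then $N_\lambda(\mathbb T_V\mathcal F)=(V\otimes N_\lambda)^{S_\varphi}$, and $c_{\lambda\mu}$ induces an isomorphism*
$$K_{\lambda\mu}\otimes N_\mu\xrightarrow{\ \sim\ }L_{\mu-\lambda}\otimes N_\lambda.\tag{7}$$

*Proof.* Fix $\nu$. Let $X^+$ be the intersection of $X$ with a closed chamber containing a regular element $\rho$ of $X$. Each such cone generates $X$, and these cones cover $X$. Let $\widehat B$ be the corresponding Borel subgroup. For $\mu\in X^+$, view $V_\mu^*$ as the space of sections of a line bundle on $\widehat G/\widehat B$.

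Let $\mathfrak a_\mu\subset\mathcal O\otimes V_\mu^*$ be the annihilator of the image of $c_{\nu-\mu,\nu}$. Proposition 7(i) and the injectivity of the maps $c$ give, for $\mu'\in X^+$,
$$s\in\mathfrak a_\mu\iff s\cdot V_{\mu'}^*\subset\mathfrak a_{\mu+\mu'}.\tag{8}$$
Let $Y\subset\operatorname{Spec}\mathcal O\times\widehat G/\widehat B$ be the common zero scheme of the $\mathfrak a_\mu$. If $s$ vanishes on $Y$, Serre vanishing gives $s\cdot V_{n\rho}^*\subset\mathfrak a_{\mu+n\rho}$ for large $n$. By (8), *every section vanishing on $Y$ lies in $\mathfrak a$*.

(i) Take $\nu=0$. Since $\mathcal N_0\neq0$, we have $1\notin\mathfrak a_0$, so $Y$ has a point $(\varphi',\widehat B')$. By (6), the finite group $\varphi'(P_F)$ lies in $\widehat B'$, and its projection to the torus is $\varphi_\theta|_{P_F}$. Hence $\varphi'|_{P_F}$ is conjugate to $\varphi_\theta|_{P_F}$. Semisimplification does not change this conjugacy class.

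(ii) By (b), the centralizer of $\varphi(P_F)$ is $\widehat T$. So the parameters with this wild restriction form the open and closed subscheme $\widehat G\times^{\widehat T}Z^1(W_F/P_F,\widehat T)$. Here $\widehat T$ acts on the smooth group of cocycles by translations. Thus $\operatorname{Spec}\mathcal O$ is the reduced orbit $\widehat G/S_\varphi$, which gives the first claim.

Now repeat the argument above with $N$ in place of $\mathcal N$. The fixed scheme of $\varphi(P_F)$ on the flag variety is the reduced finite set $\Omega\widehat B/\widehat B$. By (6) and (d), $Y$ is contained in the reduced base point. So every linear form killing the highest weight line lies in $\mathfrak a$. Hence each $c_{\lambda\mu}$ takes values in $L_{\mu-\lambda}\otimes N_\lambda$. It is injective, and Proposition 7(ii) for the triple $(\lambda,\mu,\lambda)$ shows that it is onto. ∎

By (7), all $N_\lambda$ are nonzero. Let $\mu_1+\mu_2+\mu_3=0$ in $X$. By (7), (PRV) and Proposition 7(ii), the line $L_{\mu_1}\otimes L_{\mu_2}\otimes L_{\mu_3}$ maps isomorphically onto the span of $[Z]$ in the coinvariants. Dividing by $[Z]$ gives trivializations
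$$\operatorname{ev}:L_{\mu_1}\otimes L_{\mu_2}\otimes L_{\mu_3}\xrightarrow{\ \sim\ }\Lambda.$$
They are invariant under the normalizer of $\widehat T$ and under pinned automorphisms. Under (7), they correspond to $\operatorname{tr}$.

## 7. Proof of Theorem A

Now $S=T$. After an unramified twist, $\theta$ has finite order and $\pi$ is integral. By Proposition 8(i), we may conjugate so that
$$\varphi_\pi={}^Lj\circ(\delta\varphi_\theta)$$
for a cocycle $\delta\in Z^1(W_F,\widehat T)$. We must show that $\delta$ is a coboundary.

### Step 1. A product of rank-one groups with the same model

Let $G_\alpha/F_{\pm\alpha}$ be the adjoint quotient of the subgroup generated by $T$ and the root groups of $\pm\alpha$. It is a form of $\mathrm{PGL}_2$. Let $T_\alpha$ be the image of $T$. Put
$$G^\natural=T\times\prod_{\alpha\in\Phi/\pm\Gamma}\operatorname{Res}_{F_{\pm\alpha}/F}G_\alpha,\qquad T^\natural=T\times\prod_{\alpha\in\Phi/\pm\Gamma}\operatorname{Res}_{F_{\pm\alpha}/F}T_\alpha,$$
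and embed $T$ diagonally in $T^\natural$. The roots of $G^\natural$ are indexed by $\Phi$. Its root spaces, with their Galois action and the pairings $[X,Y]/d\alpha^\vee(1)$, are those of $G$. The point $x$ gives a point $x^\natural$.

The root $\alpha$ identifies $T_\alpha(F_{\pm\alpha})$ with $F_\alpha^\times$ or with its norm-one subgroup. The norm of $\alpha^\vee(y)$ is then $y^2$ or $(y/\bar y)^2$. As $p$ is odd, there is a finite order character of $T_\alpha(F_{\pm\alpha})$ whose pullback to $1+\mathfrak p_{F_\alpha}$ is $\theta\circ N_{F_\alpha/F}\circ\alpha^\vee$. Choose the character on the factor $T$ so that the product $\theta^\natural$ restricts to $\theta$ on the diagonal.

The datum $(G^\natural,T^\natural,x^\natural,\theta^\natural)$ has the same $\theta_\alpha$, $\mathsf U$, $\chi_\alpha$ and $\epsilon_\alpha$ as the original one. In particular, $\kappa_{\theta^\natural}$ and $\kappa_\theta$ agree as representations of $T(F)\ltimes\mathsf J$.

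*This datum satisfies (d).* No root vanishes on $X\subset X^\natural$. A Weyl element of $G^\natural$ changes signs on a set $\Sigma=-\Sigma$ of roots. Suppose that it violates (d), and take $\alpha\in\Sigma$. For $\tau\in\operatorname{Gal}(E/F')$, test on the difference of the fundamental coweights of $\alpha$ and $\tau\alpha$, which lies in $X^\natural$. Since $\theta_\alpha\ne1$, we get $\tau\alpha\in\Sigma$ and $\theta_{\tau\alpha}=\theta_\alpha$. But $\prod_\tau\theta_{\tau\alpha}=1$ by (a). So $\theta_\alpha^e=1$, which is impossible for a nontrivial character of a pro-$p$ group.

*There is an integral irreducible $\pi^\natural$ containing $\kappa_{\theta^\natural}$, with*
$$\varphi_{\pi^\natural}={}^Lj^\natural\circ\varphi_{\theta^\natural}.\tag{9}$$
The formula of [LS, §2.5] for an orbit of roots is Shapiro induction from $W_{F_{\pm\alpha}}$, so we can work factor by factor. The factor $T$ is class field theory. If $T_\alpha$ is elliptic, use (GL2).

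If $T_\alpha$ is split, take the principal series. For a jump, the Weil representation restricted to the split torus is the quadratic character times a permutation representation [Ge], and $\epsilon_\alpha$ cancels that character. So, jump or not, the type is induced from the character $\theta^\natural$ of a group $\left(\begin{smallmatrix}O^\times&\mathfrak p^i\\ \mathfrak p^j&O^\times\end{smallmatrix}\right)$, where $i+j$ is the conductor of $\theta^\natural\circ\alpha^\vee$. The principal series contains this character, on the function supported on the product of the Borel subgroup with this group. This proves (9).

Thus Proposition 8(ii) applies to both $\pi$ and $\pi^\natural$. By (Inv), for $\lambda,\mu\in X$ the two have the same bimodules $K_{\lambda\mu}$, with the same action of $\mathcal W$.

### Step 2. Comparing extremal lines

Let $\Omega'=\Omega\rtimes\Gamma$, where $\Gamma$ acts by based automorphisms. It acts on the root data of both groups, and the Galois actions on $T$ and $T^\natural$ come from one homomorphism $w\mapsto\omega_w\in\Omega'$. Use the same positive roots for both groups.

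Let $n(\omega)$ and $n^\natural(\omega)$ be the Tits lifts, in the dual groups extended by pinned automorphisms. By [LS, Lemma 2.1.A], both satisfy
$$n(\omega_1)n(\omega_2)=\Big(\prod\alpha(-1)\Big)\,n(\omega_1\omega_2).$$
The product is over $\alpha>0$ with $\omega_1^{-1}\alpha<0$ and $(\omega_1\omega_2)^{-1}\alpha>0$, viewed as dual coroots. Hence $\Omega'$ acts on the family of lines $\operatorname{Hom}(L_\mu^\natural,L_\mu)$, $\mu\in X$.

For dominant $\mu$, define $\beta_\mu$ by $v_\mu^\natural\mapsto v_\mu$. The group $\Gamma$ permutes these elements. If a simple reflection $s_\alpha$ fixes $\mu$, then $n(s_\alpha)$ fixes $v_\mu$. Also $n^\natural(s_\alpha)$ fixes $v^\natural_\mu$, because it is a pinned automorphism times an element of the $\mathrm{SL}_2$ of $\alpha$. So the $\beta_\mu$ extend to an $\Omega'$-invariant trivialization of the whole family.

By [LS, §2.6], ${}^Lj(w)=r(w)n(\omega_w)$, where $r(w)$ is a product of values of dual coroots that depends only on the $\chi_\alpha$ and the positive roots. So $\widehat T^\natural\to\widehat T$ sends $r^\natural$ to $r$. We choose the cocycles so that it also sends $\varphi_{\theta^\natural}$ to $\varphi_\theta$. By (9), the action of $w$ through the two Fargues–Scholze parameters is therefore
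$$\beta_\mu\mapsto(w\mu)(\delta_w)\,\beta_{w\mu}.\tag{10}$$

### Step 3. Cancelling the model

Put
$$\Xi_\lambda=\operatorname{Hom}_{T(F)\ltimes\mathsf J_\lambda}(N_\lambda^\natural,N_\lambda).$$
By Proposition 8(ii) with $V=1$, the $(\theta,\psi)$-part of $\pi$ is a direct summand of $N_0$, and likewise for $\pi^\natural$. The group $T(F)$ acts semisimply on these summands, being compact modulo the centre. So $\kappa_\theta$ is a summand of both $N_0$ and $N_0^\natural$, and $\Xi_0\ne0$.

The group $\mathcal W$ acts on $\bigoplus\Xi_\lambda$, with $T(F)$ acting trivially. Hence $T(B_e)$ canonically identifies the $\Xi_\lambda$ along each of its orbits in $X$. By (Des), $W_F$ acts through these same identifications. The orbits are stable under translation by the subgroup $X'$ generated by the $w\mu-\mu$.

Since $K_{\lambda\mu}$ is invertible, the two isomorphisms (7) and the trivialization $\beta$ give isomorphisms $\gamma_{\lambda\mu}:\Xi_\mu\to\Xi_\lambda$, with $\gamma_{\lambda\lambda}=1$. Equivariance and (10) give
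$$\gamma_{\lambda+\nu,\mu+\nu}=\gamma_{\lambda\mu}\quad(\nu\in X'),\qquad \gamma_{w\lambda,w\mu}=(w\mu-w\lambda)(\delta_w)\,\gamma_{\lambda\mu}.\tag{11}$$

By Proposition 7(ii), $\gamma_{\lambda\mu}\gamma_{\mu\nu}\gamma_{\nu\lambda}$ is the scalar $\operatorname{ev}^\natural/(\operatorname{ev}\circ\beta^{\otimes3})$. This is an $\Omega'$-invariant function of the three differences. Dividing by the same relation for $(\lambda,\nu,\nu)$, we obtain
$$\gamma_{\lambda\mu}\gamma_{\mu\nu}=m(\mu-\lambda,\nu-\mu)\,\gamma_{\lambda\nu}$$
for an $\Omega'$-invariant function $m:X\times X\to\Lambda^\times$. By associativity, $m$ is a 2-cocycle. By Proposition 7(i), $m=1$ on dominant pairs.

### Step 4. Removing $m$

The commutator pairing of $m$ is bimultiplicative and trivial on dominant pairs, so it is trivial. As $X$ is free, $m(\mu,\nu)=y(\mu)y(\nu)/y(\mu+\nu)$ for some function $y$. Dividing by a character, we may assume $y=1$ on dominant weights.

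For $\omega\in\Omega'$, the ratio $(y\circ\omega)/y$ is a character of $X$. For based automorphisms it is trivial on dominant weights, hence trivial. For a simple reflection $s_\alpha$ it is trivial on $\alpha^\perp$, so it has the form $\mu\mapsto b_\alpha^{\langle\alpha,\mu\rangle}$. We may take $b_\alpha$ constant on the $\Gamma$-orbits of simple roots.

The fixed points of the pinned action on the adjoint dual torus form a connected group. So there is a character $y_0$ of $X$, fixed by the pinned action, with $y_0(\alpha^\vee)=b_\alpha$ for all simple $\alpha$. Then $yy_0$ is $\Omega'$-invariant. Divide $\gamma_{\lambda\mu}$ by $(yy_0)(\mu-\lambda)$. This preserves (11) and achieves
$$\gamma_{\lambda\mu}\gamma_{\mu\nu}=\gamma_{\lambda\nu}.$$

### Step 5. Conclusion

By (11), the map $\nu\mapsto\gamma_{0\nu}$ is a homomorphism $X'\to\operatorname{Aut}\Xi_0$, and
$$(w\mu)(\delta_w)\,\gamma_{0\mu}=\gamma_{0,w\mu}=\gamma_{0,w\mu-\mu}\,\gamma_{w\mu-\mu,w\mu}=\gamma_{0,w\mu-\mu}\,\gamma_{0\mu}.$$
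So $\gamma_{0,w\mu-\mu}$ is the scalar $(w\mu)(\delta_w)$. The homomorphism is therefore a character of $X'$. Extend it to a character of $X$, that is, to an element $s\in\widehat T$. Then $(w\mu)(\delta_w)=(w\mu)(s)/\mu(s)$ for all $\mu$, so $\delta_w=s\cdot w(s)^{-1}$. This proves Theorem A. ∎

## 8. Proofs of the corollaries

*Proof of Corollary B.* Let $\varphi$ be inertially discrete. As $p\nmid|\Omega|$, the group $\varphi(P_F)$ lies in a torus and its centralizer is a Levi subgroup. A finite order automorphism of a nontrivial connected semisimple group has a fixed subgroup of positive dimension. Applied to tame inertia, this shows that the Levi subgroup is a torus. Inertial discreteness now gives (a). So $\varphi$ comes from setting 2. Its packet is nonempty, because elliptic tori transfer to all inner forms, and it lies in the fibre by Theorem A.

Conversely, let $\varphi_\pi=\varphi$. Then $\pi$ is supercuspidal, by compatibility with parabolic induction. By [CF, II, Thm. 1.1.1], $\pi$ is non-singular and $\varphi|_I$ factors through the $L$-group of its torus $T$. Hence $T$ satisfies (a).

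The torus $T$ is maximally unramified in the smallest twisted Levi subgroup of the Yu datum of $\pi$, and its maximal unramified subtorus is central. So that subgroup is $T$, and $\pi$ belongs to setting 2. By Theorem A, it lies in the packet of $\varphi$. ∎

*Proof of Corollary C.* We may twist so that $\theta$ has finite order. By [FS, §X.2] and the description of the component of $\varphi$ in Proposition 8,
$$\mathbb T_V\mathcal F=\bigoplus_\lambda\mathcal F^\lambda\otimes V[-\lambda].$$
Here $\mathcal F^\lambda$ is obtained from $\mathcal F=i_{1!}\pi_0$ by the spectral action of a line bundle of weight $-\lambda$. On cohomology, the Weil group acts through $\varphi$ on the second factor.

Since $\varphi$ factors through no proper Levi subgroup, $\mathcal F^\lambda$ is supported on basic strata, with supercuspidal cohomology of finite length. Line bundles act by equivalences, so $\mathcal F^\lambda$ has only scalar endomorphisms and no negative self-extensions.

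In particular $\mathcal F^\lambda$ is indecomposable, so all its constituents are isomorphic. Map an irreducible quotient of its top cohomology into its bottom cohomology. This gives a nonzero self-extension of degree at most zero, which must be a scalar. So $\mathcal F^\lambda$ is an irreducible representation in a single degree.

The isomorphism $K_{\lambda0}\otimes N_0\cong L_{-\lambda}\otimes N_\lambda$ of (7) is $S_\varphi$-equivariant. Taking invariants gives $N_\lambda(\mathcal F^\lambda)\neq0$. So $\mathcal F^\lambda$ sits in degree $0$ at $\mathcal E_\lambda$. It contains $\kappa_{\theta'}$ for some $\theta'$ that agrees with $\theta$ on $T(F)_{0+}$.

By Theorem A for $G_\lambda$, the parameters ${}^Lj\circ\varphi_{\theta'}$ and ${}^Lj\circ\varphi_\theta$ are conjugate. The conjugating element centralizes $\varphi(P_F)$, so it lies in $\widehat T$, and $\theta'=\theta$. By Frobenius reciprocity, $\mathcal F^\lambda=\pi_\lambda$. ∎
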